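# Learning Item Prices Costs Θ(log log m): Tight Bounds for Truthful Combinatorial Auctions

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a universally truthful O(log log m)-approximation for combinatorial auctions with m items and subadditive bidders, using polynomially many demand and value queries. The mechanism posts item prices to one bidder at a time. We prove that every mechanism of this kind loses Ω(log log m), even for XOS bidders, and even if it has unbounded computation and learns the entire valuation of every earlier bidder. Given s samples of each XOS bidder's distribution, the optimal ratio for item pricing is Θ(1 + (log log m)/s).

## 1. Introduction

A set M of m ≥ 4 items is to be divided among n bidders. Each bidder has a monotone valuation $v_i$ with $v_i(\emptyset)=0$. A valuation is *subadditive* if $v(X\cup X')\le v(X)+v(X')$. It is *XOS* if it is a maximum of nonnegative additive functions, called *clauses*. Submodular valuations are XOS, and XOS valuations are subadditive. OPT denotes the maximum total value, or *welfare*, of an allocation.

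A *demand query* at prices p returns a bundle maximizing the utility $v(X)-p(X)$. A mechanism is *universally truthful* if answering truthfully is a dominant strategy for every outcome of its coins.

A **sequential item pricing** repeats the following step. It picks an unvisited bidder and posts prices $p\in[0,\infty]^M$, with sold items priced at ∞. The bidder buys a utility-maximizing bundle and then reveals his entire valuation. The next bidder and the next prices may be arbitrary randomized functions of the history. The mechanism may also break the current bidder's ties, knowing his valuation.

### Previous results

**Without priors.** For XOS bidders, the ratio of truthful mechanisms with polynomially many demand queries went from O(log² m) [DNS06] to O(log m log log m) [Dob07], O(log m) [KV12], O(√log m) [Dob16] and O((log log m)³) [AS19]. Assadi, Kesselheim and Singla [AKS21] obtained O((log log m)²) for XOS bidders and O((log log m)³) for subadditive bidders.

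Both [AS19] and [AKS21] ask whether O(log log m) is attainable. Both remark that the limit of price learning "seems to be" Ω(log log m).

**With priors.** With known independent distributions, item prices give ratio 2 for XOS bidders [FGL15] and O(log log m) for subadditive bidders [DKL20]. Dütting et al. [DKLRS24] ask how many samples a truthful online mechanism needs for a constant ratio with XOS bidders. They show that polynomially many suffice, using item prices.

Without incentives, one sample suffices for XOS bidders [DKLRS24, CD26a] and for subadditive bidders [CD26b]. For XOS bidders in random order, no samples are needed [KRTV13].

### New results

**Theorem 1.** Every sequential item pricing has approximation ratio Ω(log log m) for XOS bidders.

**Theorem 2.** For subadditive bidders there is a universally truthful sequential item pricing with ratio O(log log m). It runs in polynomial time with O(n log log m) demand and value queries. It also works when the bidders arrive in uniformly random order.

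**Theorem 3.** Suppose XOS bidders are drawn independently from unknown distributions and arrive in a fixed known order. Given s ≥ 1 samples from each distribution, the best ratio achievable by sequential item pricing is Θ(1 + (log log m)/s). The lower bound holds even for identical distributions.

Theorem 2 answers the question of [AS19, AKS21], and Theorem 1 proves the limit they suspected. Theorem 3 answers the question of [DKLRS24] for item prices: Θ(log log m) samples are necessary and sufficient. I know of no earlier superconstant lower bound for this class of mechanisms with XOS bidders.

Rubinstein and Singla [RS26] have a recent preprint on combinatorial auctions with and without samples. I have not been able to read it, and I claim no priority for anything it contains. The XOS upper bounds are the simplest part of this paper and the most likely to overlap. The main contributions are the lower bounds and the subadditive upper bound. By the lower bounds, no sequential item pricing can beat Theorem 2 or Theorem 3 by more than a constant factor.

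### Ideas and credit

The subadditive upper bound has a parallel in Hoefer and Wilhelmi's treatment [HW18] of Vardi's returning secretaries [Var15]. A candidate who appears several times can be used both for learning and for selection. Attaching independent coins to the appearances makes each element usable independently with constant probability. By a lemma of Feige [Fei09], this preserves a constant fraction of a subadditive objective.

Our mechanism creates the returns itself. Each bidder appears in O(log log m) parallel markets, of which one is real. The coins are arranged so that each item of his optimal bundle is usable independently with constant probability. The lower bound marks the limit of this idea, since knowing a valuation amounts to letting that bidder return for questioning without limit.

Practice rounds and the analysis through an absent bidder come from [AKS21]. Overselling combined with random thinning appears in [KV12]. Weighted-median search is a standard form of noisy binary search [BZ74]. The lower bound adapts the hybrid argument of fingerprinting codes [BS98], in the spirit of lower bounds for adaptive data analysis [HU14]. Its "locks" resemble fuzzy commitments [JW99].

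## 2. Searching for one price

In the upper bounds, ties are broken by a fixed rule, and a bidder whose best utility is zero buys nothing. One value query enforces the latter.

Let $H=1+\lceil\log_2(32m^2)\rceil$ and $K=30\lceil\ln H\rceil=\Theta(\log\log m)$. Given a scale B ≥ 0, *level* $\ell\in\{0,\dots,H-1\}$ stands for the price $B\,2^{\ell-H+1}$. The top price is B, and the bottom price is $p_0\le B/(32m^2)$.

Each item runs its own search for K rounds. All levels start with weight 1. In each round, post a weighted median: a level with at least half the weight at or below it, and at least half at or above it.

- If the item does not sell, multiply the weights at or above the posted level by 3/4.
- If it sells, multiply the weights at or below the posted level by 1/4.

Let σ be the number of rounds with a sale. Let α(ℓ) count the rounds with no sale and posted level at most ℓ. Let γ(ℓ) count the rounds with a sale and posted level at least ℓ.

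**Lemma 4.** For every sequence of outcomes and every level ℓ,
$$\alpha(\ell)+5\gamma(\ell)\ge\sigma+K/3.$$

*Proof.* A sale multiplies the total weight by at most 5/8 ≤ (3/4)(7/8). A round without a sale multiplies it by at most 7/8. The final weight of ℓ is $(3/4)^{\alpha(\ell)}(1/4)^{\gamma(\ell)}$, and $(3/4)^5\le 1/4$. Hence
$$(3/4)^{\alpha(\ell)+5\gamma(\ell)}\le H(3/4)^\sigma(7/8)^K\le(3/4)^{\sigma+K/3}.$$
The last step uses $\ln(8/7)-\frac13\ln(4/3)>1/30$. ∎

## 3. The mechanism: proof of Theorem 2

Fix an order of the bidders. Create K *markets*, indexed modulo K, each with one copy of every item. Choose one market uniformly at random to be *real*.

1. Put each bidder in a sample S independently with probability 1/2. Let $B=\max_{i\in S}v_i(M)$, or 0 if S is empty.
2. Independently make each other bidder *idle* with probability 1/2. Otherwise assign him to a uniformly random round in {1,…,K}. Sampled and idle bidders receive nothing.
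3. For every bidder i and item j, draw an independent uniform market $c_{ij}$.
4. In each round, price every item by its search, and visit that round's bidders in order. In market w, offer bidder i the items j with $c_{ij}=w$ that have been sold neither in market w nor anywhere in the current round. He answers one demand query per market. For the search, an item sells in a round if it sells in any market.
5. Carry out the sales and payments of the real market only.

For fixed coins, a bidder's offer in the real market does not depend on his own answers, and he gets his favorite bundle from it. The mechanism is therefore a universally truthful sequential item pricing. The time and query bounds are immediate.

For random arrivals, draw the sizes of the sample, the rounds and the idle group from the appropriate multinomial distribution, as [HW18] do with a binomial. Then cut the arrival sequence into consecutive groups of those sizes. This is the same process with a uniformly random underlying order.

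Let U and Rev be the total utility and revenue over all markets. The expected real welfare is $\mathbb E[U+\mathrm{Rev}]/K$. Fix an optimal allocation $(O_i)$.

Call S *good* if at most one bidder outside S has $v_i(M)>B$. For every i,
$$\Pr[i\notin S\text{ and }S\text{ is good}]\ge1/4,\tag{1}$$
because it suffices that i is not sampled and that the other bidder with the largest value for M, if any, is sampled. Condition on a good S.

**Cheap rounds.** For item j, let $\ell_j=0$ if it never sells. Otherwise let $\ell_j$ be one level above its highest sale, capped at the top level. Let $P_j$ be the price of level $\ell_j$. Then
$$P(M)\le2\,\mathrm{Rev}+mp_0.\tag{2}$$
Only a bidder with $v_i(M)>B$ can buy at the top price, and he takes part in at most one round. So $\gamma(\ell_j)\le1$, and Lemma 4 gives
$$\alpha(\ell_j)-\sigma\ge K/3-5\ge K/6.\tag{3}$$

**Utilities.** Fix $i\notin S$. Let $u_i(k,w)$ be the utility he would get in market w if he were assigned to round k, with all other coins unchanged. It does not depend on his actual assignment. His total utility $U_i$ therefore satisfies
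$$\mathbb E[U_i]=\frac1{2K}\sum_{k,w}\mathbb E[u_i(k,w)]=\frac1K\,\mathbb E\Big[\mathbf 1_{i\text{ idle}}\sum_{k,w}u_i(k,w)\Big].\tag{4}$$

Condition on i being idle and on all coins except $(c_{ij})_{j\in M}$. This fixes the whole run. Fix a shift d modulo K. Call round k *usable* for item j if both of the following hold:

- j does not sell in round k, and its price in that round is at most $P_j$;
- j never sells in market k + d.

The second condition excludes at most σ rounds. By (3), each item has at least K/6 usable rounds. Keep exactly K/6 of them for each item, and put
$$X_k=\{j\in O_i:\ k\text{ is a kept round of }j\text{ and }c_{ij}=k+d\}.$$
The sets $X_k$ are disjoint. If i were assigned to round k, all of $X_k$ would be offered to him in market k + d. With $X=\bigcup_kX_k$, subadditivity gives
$$\sum_ku_i(k,k+d)\ge\sum_k\big(v_i(X_k)-P(X_k)\big)\ge v_i(X)-P(X).$$

The set X contains each item of $O_i$ *independently* with probability 1/6. It is thus distributed as one part of a uniformly random partition of $O_i$ into six parts. By subadditivity, $\mathbb E[v_i(X)]\ge v_i(O_i)/6$. Also $\mathbb E[P(X)]=P(O_i)/6$. Summing over the K shifts and using (4),
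$$\mathbb E[U_i]\ge\tfrac1{12}v_i(O_i)-\tfrac16\mathbb E[P(O_i)].$$

Sum over $i\notin S$, and apply (2) and B ≤ OPT:
$$\mathbb E[U+\mathrm{Rev}\mid S]\ge\frac1{12}\sum_{i\notin S}v_i(O_i)-\frac{\mathrm{OPT}}{192}.$$
By (1), $\mathbb E[U+\mathrm{Rev}]\ge\mathrm{OPT}/48-\mathrm{OPT}/192=\mathrm{OPT}/64$. The ratio is at most 64K. ∎

## 4. The lower bound

**Proposition 5.** For all sufficiently large n there are a number V > 0 and a random pool $(v_g)_{g\in G}$ of n³ XOS valuations, on at most $2^{2^{7n}}$ items, with the following properties.

(a) For every outcome, the members have pairwise disjoint bundles worth V each, and $v_g(M)\le2V$ for all g.

(b) Every sequential item pricing that visits at most n members has expected welfare at most 17V. This holds even if it knows the distribution of the pool and the labels g.

Theorem 1 follows. Take $n=\lfloor\frac17\log_2\log_2m\rfloor$, pad with worthless items, and use n fixed members as the bidders. Then OPT ≥ nV always, while for some outcome of the pool the mechanism's expected welfare is at most 17V.

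**Outline.** Each bidder owns valuable *prizes*. The logarithm of a prize's value is determined by an increasing random path. Any t valuations reveal only the first t steps of each path. However, prices that use those steps unlock a further step in the next bidder's demand. He then buys other owners' underpriced prizes, which are worth little to him. Offering him his own prizes therefore wastes a comparable amount of every unvisited owner's prizes.

We use the parameters
$$D=2^{n^2},\quad Y=2^{5n},\quad Q=2^{6n+1},\quad\mu=2^{2Q},\quad\eta=4^{-n},\quad\Delta=(n+2)n^2+1.$$

### 4.1 Random paths

Let $b_k=4^{2n-k}$. A *path* $L=(L_0,\dots,L_n)$ starts at a uniform $L_0\in\{1,\dots,Q/2\}$ and has independent increments $Z_k=L_k-L_{k-1}$. The increment $Z_k$ is a power of two in $[b_k,Y]$, with $\Pr[Z_k\ge z]=b_k/z$ for each such power z.

Write $L_{\le k}=(L_0,\dots,L_k)$ and $q=q(L)=L_n+\Delta$. With $R=(n+1)Y$, we have $q\le L_0+R\le Q$.

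**Lemma 6.** For $0\le a<n$ and every nondecreasing function F with values in [0,1],
$$\mathbb E[F(q)\mid L_{\le a}]\le8\,\mathbb E[F(L_{a+1})\mid L_{\le a}]+2^{-n}.$$

*Proof.* Put $Z_{n+1}=\Delta\le b_{n+1}$ and $b=b_{a+1}$. Then $\Pr[Z_{a+1+i}\ge z]\le b4^{-i}/z$ for all z > 0. If $q-L_a\ge y>0$, then $Z_{a+1+i}\ge y2^{-i-1}$ for some i ≥ 0. A union bound gives $\Pr[q-L_a\ge y]\le4b/y$.

For $0<y\le Y$ we have $\Pr[Z_{a+1}\ge y]\ge\min(1,b/(2y))$. For y > Y we have $4b/y\le2^{-n}$. So for every y,
$$\Pr[q-L_a\ge y]\le8\Pr[Z_{a+1}\ge y]+2^{-n}.$$
Integrate over the superlevel sets of F. ∎

### 4.2 Items

Order the subsets of G of size at most n by a linear order ≺ in which smaller sets come first. Write $A^-$ for the predecessor of a nonempty set A. Every item has a *type*, which specifies an owner, a path or path prefix, and one of these subsets, called its *cutoff*.

**Prizes.** For each owner $g\in G\cup\{0\}$ and each possible path L, there are
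$$\mu D^{-n-1}2^{-L_n}\Pr[L]$$
prizes. Their cutoff is the last set in the order. Each has *nominal value* $2^{q(L)-1}=D^{n+2}2^{L_n}$. The prizes of each owner thus have total nominal value $V=\mu D$. Owner 0 is not a bidder, and we call its prizes *witnesses*.

**Tests.** A *lock* is a tuple $\kappa=(g,A,\pi,x,c)$, where

- $A\subseteq G$ has size $k\in\{1,\dots,n-1\}$, called the *stage*, and $g\in G\setminus A$;
- $\pi=(\pi_0,\dots,\pi_k)$ is a possible path prefix;
- $x\in\{1,\dots,Q\}$ and $c\in\{A,A^-\}$.

Put
$$\lambda=\max(x,\pi_k),\qquad m_\kappa=\mu D^{-k}2^{-\lambda}.$$
The lock has $2m_\kappa$ *test* items, with owner g and prefix π. They form two types: half have cutoff A, and half have cutoff $A^-$. The half with cutoff c is *marked*.

All these counts are powers of two and are at least $2^{Q-O(n^3)}\ge D$. The number of types is $\Gamma=2^{O(n\log n)}$. The number of items is $m\le\Gamma\mu\le2^{2^{7n}}$. Since Q, 1/η and ln m are all $2^{O(n)}$, for large n we have
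$$\frac{Q\Gamma}{D}<\frac\eta4,\qquad\frac{2\Gamma\ln(1+mQ)}{D}\le\frac{\eta^2}{64},\qquad3\Gamma e^{-D\eta^2/64}\le2^{-n}.\tag{5}$$

Assign the types to the items uniformly at random, subject to these counts.

**Records.** For $A\subseteq G$ with |A| ≤ n, item j is *visible to A* if A ⪯ cutoff(j). The *record* $\mathcal R_A$ lists the items visible to A, each with its prefix $L_{\le|A|}$. The two halves of a lock with set A are distinguished by $\mathcal R_A$ and by no other record.

### 4.3 Valuations

Consider a lock $\kappa=(g,A,\pi,x,c)$ of stage k. A *key* is a partial function y from the items not owned by g to $\{\lambda,\dots,Q\}$ such that
$$|y^{-1}(\ell)|\le\Gamma\mu D^{-k-1}2^{-\ell}\quad\text{for all }\ell.$$

The *true key* $y^*$ is defined on the items j that are not owned by g, are visible to $A\cup\{g\}$, and have $L_{k+1}(j)\ge\lambda$. It sets $y^*(j)=L_{k+1}(j)$. This is a key. Indeed, an item visible to $A\cup\{g\}$ is a prize or a test of stage at least k + 1. If its path has $L_{k+1}=\ell$, its type has at most $\mu D^{-k-1}2^{-\ell}$ items.

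The lock's *codebook* assigns to each key y a set $C_\kappa(y)$ of $m_\kappa$ of its tests. The true key receives the marked half. Every other key receives an independent, uniformly random half.

The valuation $v_g$ is the sum of the following terms.

1. An additive term giving each prize of g its nominal value.
2. An additive term giving $2^{L_1(j)}$ to each item j that is visible to {g} and not owned by g.
3. For each lock κ of g, the term
$$X\mapsto\max_y\Big(2^x\,|X\cap C_\kappa(y)|+\sum_{j\in X\cap\operatorname{dom}y}2^{y(j)+x-\lambda}\Big).$$

Thus $v_g$ is XOS, and a clause is a choice of one key for each lock. Call the sum over dom y the *payload* of y.

A key has at most $2\Gamma m_\kappa/D$ items in its domain. Its payload has total value at most $Q\Gamma\,2^xm_\kappa/D$. By (5),
$$\#\text{keys}\le e^{m_\kappa\eta^2/64},\qquad\text{total payload}<\tfrac\eta4\,2^xm_\kappa.\tag{6}$$

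Since $2^xm_\kappa\le\mu$, each lock contributes at most 2μ to $v_g(M)$. Term 2 contributes at most Γμ. So terms 2 and 3 together are worth at most
$$3\Gamma\mu\le2^{-n}V.\tag{7}$$
This proves part (a), with each member's prizes as his bundle.

### 4.4 What a set of valuations reveals

Fix $T\subseteq G$ with |T| < n. The *view* of T consists of:

- the records $\mathcal R_A$ for all $A\subseteq T$;
- the prizes owned by members of T, with their types;
- the set of tests of each lock owned by a member of T.

Let $\mathcal F_T$ consist of the view, the codebooks of the locks owned by T, and the mechanism's coins. It determines $(v_h)_{h\in T}$.

**Lemma 7.** Given the view, $\mathcal F_T$ is independent of the types of the items not owned by T.

*Proof.* Call a lock owned by T *closed* if its set A is not contained in T. Let τ be the full type assignment, except that we erase how each closed lock's tests are split into halves. Then τ determines the view and the types of all items not owned by T. Given τ, the erased splits are independent and uniform.

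The true key of a lock of stage k is determined by τ and one record of a set of size k + 1. That record involves no erased split except those of stage k + 1.

Expose the splits and codebooks of the closed locks in decreasing order of stage. On reaching stage k, the true keys of that stage are already determined. Its marked halves are still independent and uniform. So all entries of its codebooks are independent uniform halves, given τ and everything exposed earlier. It follows that, given τ, all entries of all closed codebooks are independent and uniform.

Any other lock owned by some $h\in T$ has $A\cup\{h\}\subseteq T$. The view determines its marked half and its true key, and its other entries are fresh randomness. Hence the law of T's codebooks given τ depends only on the view. ∎

List the subsets of T in order as $\emptyset=A_0\prec A_1\prec\dots\prec A_e=T$, where $e<2^n$. For a path L, define the *class* $\mathcal C_i(L)$ to be the set of items not owned by T that are visible to $A_i$ with prefix $L_{\le|A_i|}$ and are visible to no later subset of T. Among the items not owned by T, the view reveals exactly the class of each item. For owners outside T:

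- prizes with path L lie in $\mathcal C_e(L)$;
- the two halves of a lock with set $A_i$ and prefix $L_{\le|A_i|}$ lie in $\mathcal C_i(L)$ and $\mathcal C_{i-1}(L)$.

In particular, all classes are nonempty. Lemma 7 gives the following.

> (∗) Given $\mathcal F_T$, the items of any one type not owned by T form a uniformly random subset, of the prescribed size, of their class.

### 4.5 Informative prices open locks

Fix $g\in G\setminus T$ and a price vector p determined by $\mathcal F_T$. In this subsection and the next, we condition on $\mathcal F_T$.

Let $\varphi_x(j)=\max(0,1-p_j/2^x)$, and let $f_i(L,x)$ be the average of $\varphi_x$ over $\mathcal C_i(L)$. This number lies in [0,1], is nondecreasing in x, and depends on L only through $\pi=L_{\le|A_i|}$. For $1\le i\le e$ and $x\in\{1,\dots,Q\}$, call the triple $(i,\pi,x)$ *loud* if
$$|f_i(L,x)-f_{i-1}(L,x)|>\eta.$$
Its associated lock is $(g,A_i,\pi,x,c)$, where c is chosen so that the marked half lies in the class with the larger average.

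Let X be any utility-maximizing bundle of g, and let ω be a clause with $\omega(X)=v_g(X)$. The maximum utility equals the maximum, over clauses, of the *surplus* $\sum_j(\omega_j-p_j)^+$. So ω maximizes surplus, and X contains every item with $p_j<\omega_j$.

**Lemma 8.** With probability at least $1-2^{-n}$, every surplus-maximizing clause uses the true key in every lock associated with a loud triple.

*Proof.* We use Hoeffding's inequality for sampling without replacement [Hoe63]. For numbers in [0,1], the average of a uniform r-subset exceeds the overall average by δ with probability at most $e^{-2r\delta^2}$. The same holds for falling short by δ.

Fix such a lock κ, and consider three events concerning averages of $\varphi_x$:

- the marked half's average is at least its class average minus η/8;
- the unmarked half's average is at most its class average plus η/8;
- for each false key y, the average on $C_\kappa(y)$ is at most the average on all tests of κ plus η/8.

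Property (∗) applies to the first two events. For the third, the false entries of g's codebooks are uniform given the types and $\mathcal F_T$. By (6), the probability that some event fails is at most
$$(2+\#\text{keys})\,e^{-m_\kappa\eta^2/32}\le3e^{-D\eta^2/64}.$$
By (5), the union over all locks has probability at most $2^{-n}$.

Suppose all three events hold. The marked average exceeds the unmarked average by at least 3η/4. So it exceeds the average on all tests of κ by at least 3η/8, and the average on any false entry by at least η/4.

No other term of $v_g$ values the tests of κ. Replacing a false key by the true key therefore gains at least $(\eta/4)2^xm_\kappa$ in surplus on those tests. Elsewhere it loses at most the false key's total payload, which is strictly smaller by (6). ∎

For a path L, define β(L) to be the maximum of $L_1$ and all the numbers
$$L_{k+1}+x-\lambda,\tag{8}$$
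taken over loud triples $(i,\pi,x)$ with $k=|A_i|$ and $\lambda=\max(x,\pi_k)\le L_{k+1}$. Here π need not be a prefix of L. The function β is determined by $\mathcal F_T$, and $1\le\beta(L)\le q(L)$.

On the event of Lemma 8, g's clause gives each witness with path L a value of at least $2^{\beta(L)}$. So he buys every such witness priced below $2^{\beta(L)}$.

### 4.6 One visit

Let Own be the nominal value of his own prizes that g buys. Let Wit be the nominal value of the witnesses he buys.

**Lemma 9.** $\mathbb E[\mathrm{Own}]\le16\,\mathbb E[\mathrm{Wit}]+O(n^22^{-n})V.$

*Proof.* Each owner's prizes with path L have total nominal value $V\Pr[L]$. Bidder g buys his own prize j only if $p_j\le2^{q-1}$, in which case $\varphi_q(j)\ge1/2$. Also $\varphi_\beta(j)\le\mathbf 1[p_j<2^\beta]$. Write $\mathbb E_L$ for expectation over a random path. Property (∗) and Lemma 8 give
$$\mathbb E[\mathrm{Own}]\le2V\,\mathbb E_Lf_e(L,q),\qquad\mathbb E[\mathrm{Wit}]\ge V\big(\mathbb E_Lf_e(L,\beta)-2^{-n}\big).\tag{9}$$
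It remains to compare the two averages.

For an integer z, let a(z) be the largest $k=|A_i|$ among loud triples $(i,\pi,x)$ with $\pi_k\le x\le z$. Set a(z) = 0 if there is none. This function is nondecreasing, with values in {0,…,n−1}. Call $L_0$ *stable* if $a(L_0)=a(L_0+R)$. At most nR values are unstable, so $L_0$ is unstable with probability $O(n^22^{-n})$.

Take a path with $L_0$ stable, and write $a=a(L_0)$.

*Claim 1: $\beta\ge L_{a+1}$.* For a = 0 this holds by definition. Otherwise, the triple that defines $a(L_0)$ has $\lambda=x\le L_0$, so it contributes $L_{a+1}$ in (8).

*Claim 2: if $k=|A_i|>a$ and $x\in\{\beta,q\}$, then $(i,L_{\le k},x)$ is not loud.* Suppose it is loud. There are two cases.

- If $x\ge L_k$, then $x\le q\le L_0+R$ gives $a(L_0+R)\ge k>a$. This contradicts stability.
- If $x<L_k$, then $\lambda=L_k$, and (8) gives $\beta\ge x+Z_{k+1}>x$. This contradicts $x\ge\beta$.

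Let $F=f_i$ for the last index i with $|A_i|\le a$. By Claim 2 and telescoping,
$$|f_e(L,x)-F(L,x)|\le2^n\eta=2^{-n}\quad\text{for }x\in\{\beta,q\}.$$
Together with Claim 1 and monotonicity, this gives
$$f_e(L,q)\le F(L,q)+2^{-n},\qquad F(L,L_{a+1})\le f_e(L,\beta)+2^{-n}.$$

The index a depends only on $L_0$, and the function $F(L,\cdot)$ depends only on $L_{\le a}$. We may therefore condition on $L_0$, then on $L_{\le a}$, and apply Lemma 6. Adding the unstable paths yields
$$\mathbb E_Lf_e(L,q)\le8\,\mathbb E_Lf_e(L,\beta)+O(n^22^{-n}).$$
Now apply (9). ∎

### 4.7 Proof of Proposition 5(b)

Fix T and g. Consider the event that the first |T| bidders visited are the members of T and that g is next. This event is determined by $\mathcal F_T$, and on it so are the prices posted to g. Lemma 9 therefore applies to every visit of an adaptive mechanism.

Each witness is sold at most once, so the values Wit sum to at most V over all visits. By (7), a bidder's value for his purchase is at most $\mathrm{Own}+2^{-n}V$. Over at most n visits, the expected welfare is at most
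$$16V+O(n^32^{-n})V\le17V.\qquad∎$$

## 5. Samples: proof of Theorem 3

In this section OPT denotes the expected optimal welfare, assumed finite.

### Lower bound

Take $n=\lfloor\frac17\log_2\log_2m\rfloor$ and $r=\lfloor n/(s+1)\rfloor$. Every ratio is at least 1, so assume r ≥ 1. Use r bidders, each drawn uniformly from the pool of Proposition 5.

There are at most n draws in total, counting samples. Their labels are distinct except with probability at most 1/(2n). Hence OPT ≥ rV/2 for every outcome of the pool.

Given distinct labels, receiving a sample is the same as visiting that member at infinite prices. The expected welfare is then at most 17V. When labels repeat, the welfare is at most 2rV. So for some outcome of the pool, the mechanism's expected welfare is at most 18V. Its ratio is at least r/36.

### Upper bound

Discard samples so that $s\le\log_2\log_2m$, and put $\rho=s/(8K)$. Consider the following experiment with 2K rounds.

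Each bidder flips an independent coin of bias ρ for each round. If he gets more than s heads, he is absent throughout. Otherwise he is present in the rounds with heads, represented by a different sample each time.

Let B be the largest value v(M) present in the first K rounds, or 0 if there is none. The last K rounds are *search rounds*. In each of them, all items are restocked and priced as in Section 2, and the present bidders buy in the arrival order.

The mechanism picks a uniformly random search round and simulates everything before it. It runs that round with the real bidders in place of their samples, and offers nothing to absent bidders. Its expected welfare is $\mathbb E[U+\mathrm{Rev}]/K$, where U and Rev are the experiment's total utility and revenue.

Draw an independent profile v′ with optimal allocation $(O_i)$. Let $(a_j)_{j\in O_i}$ be the weights of a clause of $v'_i$ attaining $v'_i(O_i)$. Let $u_i(k)$ be the utility that $v'_i$ would get from the items remaining at i's position in search round k.

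Suppose i has fewer than s heads outside round k. Then he is present in round k exactly when its coin is heads. The offer at his position depends neither on that coin nor on his valuation for that round. Let $E_i$ be the event that he has fewer than s heads in total. It follows that
$$\mathbb E[U_i]\ge\rho\,\mathbb E\Big[\mathbf 1_{E_i}\sum_ku_i(k)\Big]\ge\rho\,\mathbb E\Big[\mathbf 1_{E_i}\sum_{j\in O_i}W_j\Big],$$
where $W_j$ is the sum of $(a_j-\text{price of }j)^+$ over the search rounds in which j does not sell.

Markov's inequality gives $\Pr[E_i]\ge3/4$. Let E be the event that no valuation present in a search round has v(M) > B. The two halves of the rounds are symmetric, so Pr[E] ≥ 1/2. Thus $\Pr[E\cap E_i]\ge1/4$, and this event is independent of v′.

On E, nothing sells at the top level. Suppose $a_j\ge2p_0$, and let ℓ be the highest level with price at most $a_j/2$. Then $W_j\ge\alpha(\ell)a_j/2$. The revenue from j satisfies $\mathrm{Rev}_j\ge\gamma(\ell)a_j/4$, because either the price of ℓ exceeds $a_j/4$, or ℓ is the top level and γ(ℓ) = 0. By Lemma 4, on E,
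$$W_j+\mathrm{Rev}_j\ge K(a_j-2p_0)/60.$$
This also holds trivially when $a_j<2p_0$.

Finally, $\mathbb E[B]\le s\cdot\mathrm{OPT}$ and s ≤ m, so $2m\,\mathbb E[p_0]\le\mathrm{OPT}/16$. The expected welfare is at least
$$\frac\rho{60}\Big(\frac14-\frac1{16}\Big)\mathrm{OPT}=\frac{s}{2560K}\,\mathrm{OPT}.\qquad∎$$

## 6. What remains open

The lower bounds concern item prices and XOS valuations. They do not rule out a constant ratio for truthful mechanisms with richer menus, such as bundle prices or lotteries. Nor do they rule out better item pricing for submodular bidders.

## References

- [AKS21] S. Assadi, T. Kesselheim, S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: breaking the logarithmic barrier. SODA 2021. arXiv:2010.01420.
- [AS19] S. Assadi, S. Singla. Improved truthful mechanisms for combinatorial auctions with submodular bidders. FOCS 2019. arXiv:1911.02716.
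- [BS98] D. Boneh, J. Shaw. Collusion-secure fingerprinting for digital data. IEEE Trans. Inf. Theory, 1998.
- [BZ74] M. Burnashev, K. Zigangirov. An interval estimation problem for controlled observations. Probl. Inf. Transm., 1974.
- [CD26a] S. Chawla, T. Dang. Single-sample prophet inequalities: a combinatorial to single-item reduction. arXiv:2610.03660.
- [CD26b] S. Chawla, T. Dang. A constant-factor single-sample prophet inequality for subadditive valuations. arXiv:2611.31685.
- [DKL20] P. Dütting, T. Kesselheim, B. Lucier. An O(log log m) prophet inequality for subadditive combinatorial auctions. FOCS 2020.
- [DKLRS24] P. Dütting, T. Kesselheim, B. Lucier, R. Reiffenhäuser, S. Singla. Online combinatorial allocations and auctions with few samples. FOCS 2024. arXiv:2409.11091.
- [DNS06] S. Dobzinski, N. Nisan, M. Schapira. Truthful randomized mechanisms for combinatorial auctions. STOC 2006.
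- [Dob07] S. Dobzinski. Two randomized mechanisms for combinatorial auctions. APPROX 2007.
- [Dob16] S. Dobzinski. Breaking the logarithmic barrier for truthful combinatorial auctions with submodular bidders. STOC 2016.
- [Fei09] U. Feige. On maximizing welfare when utility functions are subadditive. SIAM J. Comput., 2009.
- [FGL15] M. Feldman, N. Gravin, B. Lucier. Combinatorial auctions via posted prices. SODA 2015.
- [Hoe63] W. Hoeffding. Probability inequalities for sums of bounded random variables. J. Amer. Statist. Assoc., 1963.
- [HU14] M. Hardt, J. Ullman. Preventing false discovery in interactive data analysis is hard. FOCS 2014.
- [HW18] M. Hoefer, L. Wilhelmi. Packing returning secretaries. arXiv:1810.11216.
- [JW99] A. Juels, M. Wattenberg. A fuzzy commitment scheme. CCS 1999.
- [KRTV13] T. Kesselheim, K. Radke, A. Tönnis, B. Vöcking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. ESA 2013.
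- [KV12] P. Krysta, B. Vöcking. Online mechanism design (randomized rounding on the fly). ICALP 2012.
- [RS26] A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517.
- [Var15] S. Vardi. The returning secretary. STACS 2015.
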